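# $\boldsymbol\delta^1_n=\omega_2$ With Determinacy

Claude

*Autonomous unpublished manuscript*

The projective ordinal $\boldsymbol\delta^1_n$ is the least upper bound of the lengths of boldface $\Delta^1_n$ prewellorderings of the reals. If it reaches $\omega_2$, then the continuum hypothesis has a projective counterexample. Steel-Van Wesep [82] and Woodin [99] showed that $\boldsymbol\delta^1_2=\omega_2$ is consistent with $\mathrm{AD}^{L(\mathbb R)}$. Other ways to increase $\boldsymbol\delta^1_2$ appear in Ketchersid-Larson-Zapletal [07], Claverie-Schindler [09] and De Bondt-Veličković [23].

Friedman-Woodin [95] obtained $\boldsymbol\delta^1_2=\omega_2$ without sharps and $\boldsymbol\delta^1_3=\omega_2$ with sharps. They code over small inner models, where determinacy fails. In the presence of large cardinals, no proper forcing increases a projective ordinal (Foreman-Magidor [95]). As far as we know, in every model of $\mathrm{ZFC}+\mathrm{AD}^{L(\mathbb R)}$ analysed until now, either $\boldsymbol\delta^1_2=\omega_2$ or all the projective ordinals lie below $\omega_2$.

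We prove that every projective ordinal can be $\omega_2$, with full determinacy in $L(\mathbb R)$.

**Theorem.** *Assume that there are a strong cardinal and a proper class of Woodin cardinals. For each $n\ge3$ there is a generic extension of $L(\mathbb R)$, with the same reals, which satisfies $\mathrm{ZFC}$ and $2^\omega=\omega_2=\boldsymbol\delta^1_n$.*

In this model $L(\mathbb R)$ satisfies AD and $\boldsymbol\delta^1_m<\omega_2$ for $m<n$. So under determinacy the projective failure of CH can begin at any prescribed level.

We collapse the ordinals below $\boldsymbol\delta^1_n$ by adding a chain of countable sets. Each initial segment of the chain will be generic over an iterate of a fixed countable model, and these iterates form a $\Sigma^1_n$ family. Boundedness then protects $\boldsymbol\delta^1_n$, as it protects $\boldsymbol\delta^1_2$ in the $\mathbb P_{\max}$ extension of Woodin [99]. We borrow two further ideas. One is Hjorth's use of genericity iterations to represent a given ordinal by a generic real (Hjorth [96]; see Sargsyan [21]). The other is the construction of Radin generics from iterated ultrapowers (Radin [82], Mitchell [82]).

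We first list the results that we quote. Fix $n\geq3$, and put $k=n-3$ and $\delta=\boldsymbol\delta^1_n$. As usual, $M_k(a)$ is the canonical inner model with $k$ Woodin cardinals over $a$, and $M_0(a)=L(a)$. The complexity of a relation on $HC$ means its complexity in the codes.

**Facts.**

1. The relation $N=M_k^\#(a)$ is $\Pi^1_{k+2}$ (Steel [95]).

2. Let $\Gamma=\Game^{k+1}({<}\omega^2\text{-}\Pi^1_1)$. There is a complete $\Pi^1_{k+2}$ set $P\in\Gamma$ with a projective scale $\langle\varphi_i\mid i<\omega\rangle$, each of whose prewellorderings is in $\Gamma$. For odd $k$ this is the second periodicity theorem. For even $k$ see Steel [83].

3. If $B\in\Gamma$, then "$x\in B$" is expressed in $M_k(x)$ by a fixed formula with finitely many indiscernibles as parameters (Martin [83], Neeman [95], [02]). The same holds in $M_k(a)[g]$ when $a$ is countable and transitive and $g$ is generic for a forcing contained in $a$. Indeed, a further collapse turns this model into some $M_k(z)$.

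4. The ranks of boldface $\Sigma^1_m$ wellfounded relations are below $\boldsymbol\delta^1_m$ and cofinal in it, and $\boldsymbol\delta^1_m$ is regular in $L(\mathbb R)$ (Moschovakis [09]).

5. Every set of reals in $L(\mathbb R)$ is universally Baire, and every universally Baire relation has a universally Baire uniformization. If $A$ is universally Baire, so is every set of reals definable over $(HC,\in,A)$, and the theory of this structure is generically absolute (Larson [04], Steel [09]).

6. Let $T^*$ be the tree of a $\Pi^1_{2m+1}$ scale on a complete $\Pi^1_{2m+1}$ set. An inner model containing $T^*$ contains witnesses to all true $\Sigma^1_{2m+2}$ statements about its reals. For each real $z$, the set $\mathbb R\cap L[T^*,z]$ is countable and projective in $z$ (Moschovakis [09], 8G).

Arrange that the ranges of the $\varphi_i$ are consecutive intervals of ordinals, with union $\lambda$. Let $T$ be the tree of this scale. Every $\Sigma^1_n$ set is $\lambda$-Suslin in $L(\mathbb R)$, so $\delta\le(\lambda^+)^{L(\mathbb R)}$ by the Kunen-Martin theorem.

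**Definitions.** For a countable set $\sigma$ of reals, the *trace* of $\sigma$ is
$$X(\sigma)=\{\varphi_i(x)\mid x\in\sigma\cap P,\ i<\omega\}.$$
For a trace $X$, let $\bar X\in HC$ be the transitive collapse of $(X,<,T\restriction X)$. The passage from an enumeration of $\sigma$ to $\overline{X(\sigma)}$ is projective.

Call $\sigma$ *elementary* if $(\omega,\sigma)$ is an elementary submodel of second order arithmetic. Some $\varphi_i$ has uncountable length, since $P$ is not analytic. So for elementary $\sigma$ the ordertype of $X(\sigma)$ exceeds every ordinal coded in $\sigma$.

**Lemma 1.**

(a) *A trace $X$ is determined by $\bar X$.*

(b) *If $\sigma$ is elementary and $g$ is Cohen generic over $\sigma$, then $\sigma[g]$ is elementary and has the same trace.*

(c) *Let $a$ be countable and transitive, and let $\mathbb B\subseteq a$ be a forcing in $M_k(a)$. Suppose that $g$ is generic over $M_k(a)$ and $\dot x^g\in P$. For each $i$ there is $p\in g$ such that $\dot x^{g'}\in P$ and $\varphi_i(\dot x^{g'})=\varphi_i(\dot x^g)$ for every generic $g'$ containing $p$.*

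*Proof.* (a) Let $e:X(\sigma)\to X(\sigma')$ be an isomorphism. For $x\in\sigma\cap P$ the pair $(x,\langle e(\varphi_i(x))\mid i<\omega\rangle)$ is a branch of $T$. Hence $\varphi_i(x)\le e(\varphi_i(x))$. So $e(\xi)\ge\xi$ for all $\xi$, and the same holds for $e^{-1}$.

(b) The members of $\sigma[g]$ are the values at $g$ of Borel functions $f$ coded in $\sigma$. A projective Skolem function composed with $f$ is Borel on a comeager set. By the Kuratowski-Ulam theorem $\varphi_i\circ f$, where defined, is locally constant on a comeager set. By elementarity $\sigma$ contains codes for these sets and functions, and reals realizing the constant values.

(c) Let $D$ consist of those $p$ such that either $p$ forces $\dot x\notin P$, or $(p,p)$ forces that both copies of $\dot x$ lie in $P$ and have the same $\varphi_i$-value. By Fact 3, $D\in M_k(a)$. It is dense by the local constancy just noted. Take $p\in g\cap D$, and compare $g$ and $g'$ with a third filter through $p$ which is generic over both extensions. $\dashv$

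Next we describe the countable models and their iterations.

Let $\kappa$ be strong; it is a limit of Woodin cardinals. Fix an extender $E$ on $\kappa$ whose ultrapower contains $V_{\kappa+2}$ and is closed under $\kappa$-sequences. Let $u$ be the derived measure sequence:
$$u(0)=\kappa,\qquad u(\tau)=\{B\subseteq V_\kappa\mid u\restriction\tau\in i_E(B)\}.$$
Its initial segments of length below $(2^\kappa)^+$ are good measure sequences (Cummings and Woodin; see Cummings-Friedman-Golshani [15]). By counting there is a weak repeat point $\rho<(2^\kappa)^+$. This means that a set lying in $u(\tau)$ for all $0<\tau<\rho$ also lies in $u(\rho)$. We cut $u$ off after $u(\rho)$.

**Definitions.** Let $A$ be universally Baire and let $\theta$ be large. A *seed for $A$* is a countable transitive $\mathcal P$ with an elementary $\pi:\mathcal P\to V_\theta$ whose range contains $\kappa,E,u$ and $A$. We use the letters $\kappa,E,u,\rho$ also for the corresponding objects of $\mathcal P$ and its iterates. A forcing is *small* if its rank is below the first inaccessible above $\kappa$.

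By Fact 5, if $\mathcal Q$ is any seed for $A$ and $N$ is a small generic extension of $\mathcal Q$, then
$$(HC^N,\in,A\cap N)\prec(HC,\in,A).\tag{$*$}$$
Moreover $A\cap N$ is computed in $N$ from the preimage of a tree for $A$. In particular $\mathbb R\cap N$ is elementary.

A model is *correct* if it is wellfounded and computes $M_k^\#(a)$ correctly for all transitive $a$ in its $V_\kappa$. Seeds are correct.

A *window* is an interval $(\eta,\nu)$, with $\eta<\kappa$, where $\nu$ is the least ordinal above $\eta$ that is Woodin in $M_k(V_\nu)$. Note that $\nu<\kappa$. A *window tree* is a countable normal iteration tree, based on such a $V_\nu$ and with critical points above $\eta$, all of whose models are correct. We use only extenders whose length and strength are equal and inaccessible.

An *iteration* of $\mathcal P$ is a countable linear stack of correct models. Each step is either a window tree with a last model or the ultrapower by $E$, and direct limits are taken at limit stages.

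**Lemma 2.** *Let $\mathcal P$ be a seed for $A$.*

(a) *Every iterate of $\mathcal P$ embeds into $V_\theta$ by a map commuting with $\pi$. So it is again a seed for $A$, and iterations can be continued by $E$ and through countable limits.*

(b) *Let $(\eta,\nu)$ be a window of an iterate and let $x$ be a real. Some tree in this window has a last model $\mathcal Q'$ such that $x$ is generic over $M_k(V_{\nu'}^{\mathcal Q'})$ for the extender algebra. Here $\nu'$ is the image of $\nu$.*

(c) *Let $A^{\mathcal P}$ be the set of members of $A$ that lie in a small generic extension of an iterate of $\mathcal P$. Then $A^{\mathcal P}$ is boldface $\Sigma^1_n$.*

*Proof.* We claim that a window tree $\mathcal T$ of limit length has at most one cofinal branch with correct direct limit. Suppose that $b\ne c$ are two such branches, and let $M$ be the common part model. Then $M_k^\#(M)$ belongs to both direct limits. So does its theory $S$ with parameters in $M$.

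By Martin-Steel [94], Theorem 2.2, $\delta(\mathcal T)$ is Woodin with respect to the sets common to both limits. Hence it is Woodin in $M_k(M)$, and there is $\mu\in(\eta,\delta(\mathcal T))$ with $(V_\mu^M,S\cap V_\mu^M)\prec(M,S)$. The hull of $V_\mu^M$ in $M_k^\#(M)$ collapses to $M_k^\#(V_\mu^M)$. So $\mu$ is Woodin in $M_k(V_\mu^M)$. This contradicts the minimality of $i_b(\nu)$ and proves the claim.

By Martin-Steel [94], Theorem 3.12, a countable tree on a seed has a maximal branch or a last model that embeds back into $V_\theta$. Models that embed back are correct. By the claim, such a maximal branch must be cofinal. So window trees are realized in $V_\theta$ and can always be continued. The ultrapower by $E$ is realized by countable completeness, and realizations pass to direct limits. This proves (a).

Part (b) is Woodin's genericity iteration (see Steel [10], §7). We allow disjunctions indexed by arbitrary sets in $V_\nu$, so that no choice is needed in $M_k(V_\nu)$. The strategy just found is projective, so the usual argument shows that the process stops before $\omega_1$.

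Part (c) follows from Fact 1, since membership in $A$ is read from the images of a fixed tree in $\mathcal P$. $\dashv$

Let $\mathcal Q$ be an iterate and let $\mu\le\kappa$ be inaccessible in $\mathcal Q$. Put
$$X(\mathcal Q,\mu)=\{\varphi_i(x)\mid i<\omega,\ x\in P,\ x\text{ is generic over }\mathcal Q\text{ for a forcing in }V_\mu^{\mathcal Q}\}.$$
By Lemma 1(c), this is the trace of $\mathbb R\cap\mathcal Q[g][g']$ whenever $g$ is generic for a forcing in $V_\mu^{\mathcal Q}$ and $g'$ is generic for $\mathrm{Col}(\omega,{<}\mu)$. Hence its collapse is projectively definable from a code for $V_\mu^{\mathcal Q}$, and by $(*)$
$$\mu\le\operatorname{ordertype}X(\mathcal Q,\mu)<(\mu^+)^{\mathcal Q}.$$

**Lemma 3.** *Suppose that the iterate $\mathcal Q$ is coded in an elementary set $\sigma$, and that $\eta<\kappa^{\mathcal Q}$. There is a stack of $\omega$ window trees on $\mathcal Q$, all above $\eta$, whose limit $\mathcal Q'$ satisfies $X(\mathcal Q',\kappa^{\mathcal Q'})=X(\sigma)$.*

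*Proof.* List $\sigma\cap P$ as $\langle x_j\mid j<\omega\rangle$, and let $\langle\xi_j\mid j<\omega\rangle$ be cofinal in $\kappa^{\mathcal Q}$. At step $j$ choose a window above $\eta$, above the current image of $\xi_j$, and above the images of the earlier windows. Apply Lemma 2(b) to $x_j$. By elementarity we may take each tree to be coded in $\sigma$.

The embeddings are continuous at $\kappa$. So every rank initial segment of $\mathcal Q'$ below $\kappa^{\mathcal Q'}$ is already a rank initial segment of a finite stage, and is therefore coded in $\sigma$. Thus $\sigma$ contains generics through all conditions of the relevant forcings, and Lemma 1(c) gives $X(\mathcal Q',\kappa^{\mathcal Q'})\subseteq X(\sigma)$.

Conversely, $x_j$ is generic over $M_k(V_{\nu'}^{\mathcal Q'})$ for some $\nu'<\kappa^{\mathcal Q'}$. By Lemma 1(c), some condition pins down $\varphi_i(x_j)$. A $\mathcal Q'$-generic through that condition is also generic over $M_k(V_{\nu'}^{\mathcal Q'})$. Hence $\varphi_i(x_j)\in X(\mathcal Q',\kappa^{\mathcal Q'})$. $\dashv$

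We now apply Lemma 3 along a whole chain of traces.

**Definitions.** A *chain* is a continuous increasing sequence $s=\langle X_\alpha\mid\alpha\le\gamma\rangle$ of traces, with $\gamma<\omega_1$ and $X_0=\emptyset$. We require that each $X_{\alpha+1}$ be the trace of an elementary set containing a code for $\langle\bar X_{\alpha'}\mid\alpha'\le\alpha\rangle$. Write $\bar s$ for the sequence of collapses, which determines $s$. Write $\eta_\alpha$ for the ordertype of $X_\alpha$. The $\eta_\alpha$ increase strictly, so $\eta_\alpha\ge\alpha$.

An end extension $t$ of $s$ is a *$y$-extension* if the elementary sets for its new successor terms can be chosen to contain the real $y$.

Let $\mathcal P$ be a seed containing $\bar s$, and let $t=\langle X_\alpha\mid\alpha\le\beta\rangle$ properly extend $s$. A *realization* of $t$ is an iteration of $\mathcal P$ with distinguished models $\mathcal Q_\alpha$, for $\gamma<\alpha\le\beta$, satisfying the following. Here $\kappa_\alpha$ denotes $\kappa^{\mathcal Q_\alpha}$.

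- $\mathcal Q_{\gamma+1}$ is the limit of a stack of $\omega$ window trees on $\mathcal P$.
- $\mathcal Q_{\alpha+1}$ is the limit of such a stack on $\operatorname{Ult}(\mathcal Q_\alpha,E)$, above the first inaccessible past $\kappa_\alpha$.
- At limit $\alpha$, $\mathcal Q_\alpha$ is the direct limit.
- $X(\mathcal Q_\alpha,\kappa_\alpha)=X_\alpha$.

The sequence of $\kappa_\alpha$ is continuous, all later models agree with $\mathcal Q_\alpha$ on $V_{\kappa_\alpha+1}$, and $\kappa_\alpha\le\eta_\alpha<\kappa_{\alpha+1}$.

Being a realization is a projective relation in $\mathcal P$, $\bar s$ and $\bar t$. Fix $m$ such that it is $\Sigma^1_{2m+2}$, take $T^*$ as in Fact 6, and write $L\langle a\rangle$ for $L[T^*,a]$. Fact 6 gives:

$(\dagger)$ An elementary set containing codes for $a$ and for a countable ordinal $\eta$ contains codes for all subsets of $\eta$ in $L\langle a\rangle$.

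**Lemma 4.** *If $y$ computes a code for $\mathcal P$, then every proper $y$-extension $t$ of $s$ has a realization.*

*Proof.* For $\gamma\le\alpha<\beta$ fix an elementary $\sigma_{\alpha+1}$ witnessing that $t$ is a $y$-extension. Call a realization of $t\restriction(\alpha+1)$ *good* if it is coded in $L\langle y,\bar t\restriction(\alpha+1)\rangle[g]$ for some $g$ of the following kind. It is generic for a finite product of forcings $\mathrm{Col}(\omega,\eta)$ with $\eta\le\eta_\alpha$, both over $L\langle y,\bar t\rangle$ and over every $\sigma_{\alpha'+1}$ with $\alpha'\ge\alpha$. For $\alpha=\gamma$ the empty realization counts as good.

We show by induction on $\alpha'\le\beta$ that a good realization at any $\alpha\le\alpha'$ extends to a good one at $\alpha'$. It is enough to find some extension. For we can then add to $g$ one more generic, for $\mathrm{Col}(\omega,\eta_{\alpha'})$, and apply Fact 6.

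Suppose $\alpha'=\alpha''+1$. First extend to a good realization at $\alpha''$, with generic $g''$. By $(\dagger)$ a name for its code is coded in $\sigma_{\alpha'}$. So the realization is coded in $\sigma_{\alpha'}[g'']$, which by Lemma 1(b) is elementary with trace $X_{\alpha'}$. Take the ultrapower by $E$, unless $\alpha''=\gamma$, and apply Lemma 3.

Suppose $\alpha'$ is a limit. Extend successively along an $\omega$-sequence cofinal in $\alpha'$, and take the direct limit. Its $V_\kappa$ is the union of the earlier ones, so $X(\mathcal Q_{\alpha'},\kappa_{\alpha'})=X_{\alpha'}$ by continuity. $\dashv$

**Lemma 5.** *Given a realization with last model $\mathcal Q=\mathcal Q_\beta$, there is a sequence $\vec w=\langle w_\alpha\mid\gamma<\alpha\le\beta\rangle$, definable from it, with $w_\alpha(0)=\kappa_\alpha$ and the following properties.*

(a) *$\mathcal Q[\vec w]$ is a small generic extension of $\mathcal Q$ with the same reals as $\mathcal P$.*

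(b) *For $\alpha<\beta$, $\vec w\restriction(\alpha+1)$ is generic over $\mathcal Q$ for a forcing in $V^{\mathcal Q}_{\kappa_{\alpha+1}}$.*

(c) *Let $N$ be a small generic extension of $\mathcal Q[\vec w]$ and let $a\in HC^N$. Every subset of $\eta_\beta$ in $L\langle a,\bar t\rangle$ belongs to $N$.*

*Proof.* Let $i_{\alpha'\alpha}$ be the iteration maps, and let $u_\alpha,\rho_\alpha$ be the $u,\rho$ of $\mathcal Q_\alpha$. We define $\tau_\alpha\le\rho_\alpha$ and put $w_\alpha=u_\alpha\restriction\tau_\alpha$. For successor $\alpha$ let $\tau_\alpha=1$. For limit $\alpha$, say that $\alpha'<\alpha$ *hits* $\tau$ if $i_{\alpha'\alpha}(\tau_{\alpha'})=\tau$. Let $\tau_\alpha$ be the least nonzero $\tau<\rho_\alpha$ that is not hit cofinally often, or $\rho_\alpha$ if there is none.

Let $\alpha$ be a limit with $\tau_\alpha<\rho_\alpha$. Choose $\alpha_0$ such that $\tau_\alpha=i_{\alpha_0\alpha}(\tau^*)$ and $\tau_\alpha$ is not hit from $\alpha_0$ on. For $\alpha_0<\alpha'<\alpha$ the definition gives $\tau_{\alpha'}\le i_{\alpha_0\alpha'}(\tau^*)$, and equality is excluded. So a tail of $\alpha$ hits only ordinals below $\tau_\alpha$.

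Now let $\alpha$ be any limit, and let $B\subseteq V_{\kappa_\alpha}$ belong to $\mathcal Q_\alpha$. For all large $\alpha'<\alpha$,
$$w_{\alpha'}\in B\iff B\in u_\alpha(i_{\alpha'\alpha}(\tau_{\alpha'})).$$
This holds because the window trees following the $\alpha'$th ultrapower fix $w_{\alpha'}$. Hence $B$ contains a tail of $\vec w\restriction\alpha$ if and only if $B$ lies in every measure of $w_\alpha$. When $\tau_\alpha=\rho_\alpha$ we use here that $\rho_\alpha$ is a weak repeat point.

This is Mitchell's criterion for genericity (Mitchell [82]; see Cummings et al. [17], Theorem 3.22). So for each limit $\alpha$, $\vec w\restriction\alpha$ is generic over $\mathcal Q$ for the Radin forcing of $w_\alpha$. Radin forcing adds no bounded subsets of its first point. Parts (a) and (b) follow.

For (c), collapse $\eta_\beta$ over $N$. The reals of the resulting model form an elementary set. It contains a code for $\bar t$, which is projectively definable from codes for $\bar s$, $V_{\kappa_\beta}^{\mathcal Q}$ and $\vec w$. By $(\dagger)$ the given set lies in this model. Taking two mutually generic collapses, we see that it lies in $N$. $\dashv$

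We can now define the forcing over $L(\mathbb R)$. It has two steps.

The conditions of $\mathbb P$ are pairs $(s,y)$, where $s$ is a chain and $y$ is a real. We put $(t,z)\le(s,y)$ if $y\le_Tz$ and $t$ is a $y$-extension of $s$. This forcing is countably closed, so it adds no reals and preserves DC. A generic $G$ gives a chain $\langle X_\alpha\mid\alpha<\omega_1\rangle$ with union $\lambda$. Thus $\lambda$ has cardinality $\omega_1$ in $L(\mathbb R)[G]$. Write $s_\gamma=\langle X_\alpha\mid\alpha\le\gamma\rangle$.

A *stream* is a sequence $h=\langle h_\xi\mid\xi<\ell\rangle$, with $\ell<\omega_1$ and $h_\xi:\omega\to\xi+1$. If $h'$ extends $h$, then genericity of $h'\setminus h$ refers to the forcing that adds the new terms by finite conditions.

In $L(\mathbb R)[G]$ the conditions of $\mathbb H$ are pairs $(h,y)$, where $h$ is a stream and $y$ is a real. We put $(h',z)\le(h,y)$ if $y\le_Tz$, $h'$ extends $h$, and $h'\setminus h$ is generic over $L\langle y,h,\bar s_\gamma\rangle$ for every $\gamma<\omega_1$. The product lemma shows that this order is transitive. We write $H$ both for a generic filter and for the stream of length $\omega_1$ that it gives.

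A *stem* is a pair $t=(s,h)$, where $s$ is a chain of length $\gamma+1$ and $h$ is a stream of length $\eta_\gamma+1$. From now on $t$ denotes a stem, and $(t,y)$ denotes the condition $((s,y),(h,y))$ of $\mathbb P*\mathbb H$. Two conditions with the same stem are compatible.

**Lemma 6.** *$\mathbb P*\mathbb H$ adds no reals, and the conditions $(t,y)$ are dense.*

*Proof.* Fix a real $y$, a stream $h$ and a countable $\ell$. Given $(s,z)\in\mathbb P$, take a seed $\mathcal P$ containing $\bar s,y,h$ and a code for $\ell$. Let $z^*$ compute $z$ and a code for $\mathcal P$. By Lemmas 4, 5(a) and 5(c),

$(\ddagger)$ $(s,z^*)$ forces that for all $\gamma$, every subset of $\ell$ in $L\langle y,h,\bar s_\gamma\rangle$ belongs to $\mathcal P$.

So in $L(\mathbb R)[G]$ there are only countably many such subsets. Hence any condition of $\mathbb H$ can be extended to any greater countable length, through any given finite condition on the new coordinates.

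Work in $L(\mathbb R)[G]$. Let $D_j$, $j<\omega$, be dense open in $\mathbb H$, and fix a condition. Take a countable elementary submodel $Y$ of a large rank containing these objects, and let $\ell=Y\cap\omega_1$. We build a descending sequence $(h^j,y^j)$ in $Y$, starting from the given condition, meeting the $D_j$, and with lengths tending to $\ell$.

We also arrange that $\bigcup_jh^j\setminus h^i$ is generic over $L\langle y^i,h^i,\bar s_\gamma\rangle$, for all $i$ and $\gamma$. For each $i$ there are countably many dense sets to meet. Let $D$ be one of them, considered at a stage $j\ge i$. Since $h^j\setminus h^i$ is generic, some $q\in D$ agrees with $h^j$ on the coordinates of $h^j$. The finite condition $q$ belongs to $Y$, so we can extend $h^j$ through $q$ inside $Y$. The union of the $h^j$, with a real computing all the $y^j$, is a lower bound. Thus $\mathbb H$ adds no reals.

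For density, start with $((s,z),(h,y))$. Extend $s$ until its last $\eta_\gamma$ exceeds the length of $h$. Apply $(\ddagger)$ with $\ell=\eta_\gamma+1$, and extend $h$ to length $\ell$ generically over $\mathcal P$. The seed contains $y$, so $z^*$ can serve as the real in both coordinates. $\dashv$

Call $((s,h),y)$ *seeded for $A$* if $y$ computes a code for a seed $\mathcal P$ for $A$ which contains $\bar s$ and $h$. Any condition $(t,y)$ can be made seeded for $A$ by strengthening $y$. For generic $G*H$ put
$$t_\gamma=(s_\gamma,H\restriction(\eta_\gamma+1)).$$
Each $t_\gamma$ lies in $L(\mathbb R)$. When we speak of coding it, or of definability from it over $HC$, we replace $s_\gamma$ by $\bar s_\gamma$.

**Lemma 7.** *Suppose that $(t_{\gamma_0},y)\in G*H$ is seeded for $A$, with seed $\mathcal P$, and that $\gamma>\gamma_0$.*

(a) *$t_\gamma$ is coded in a small generic extension of an iterate of $\mathcal P$.*

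(b) *If the real $z$ is definable over $(HC,\in,A)$ from $t_\gamma$ and $\gamma_0$, then $(t_\gamma,z)\in G*H$.*

*Proof.* Let $\beta>\gamma$. Put $h=H\restriction(\eta_{\gamma_0}+1)$ and $h'=H\restriction(\eta_\beta+1)$. Then $s_\beta$ is a $y$-extension of $s_{\gamma_0}$, and $h'\setminus h$ is generic over $L\langle y,h,\bar s_\beta\rangle$.

Take $g\subseteq\mathrm{Col}(\omega,\eta_\beta)$ generic over $L\langle y,h,\bar s_\beta\rangle[h']$. By Lemma 4 and Fact 6, $L\langle y,h,\bar s_\beta\rangle[g]$ contains a realization of $s_\beta$. Let $\mathcal Q$ and $\vec w$ be as in Lemma 5. By the product lemma, $h'\setminus h$ is generic over $\mathcal Q[\vec w]$.

Let
$$N=\mathcal Q[\vec w\restriction(\gamma+1)][H\restriction(\eta_\gamma+1)].$$
The function $H_{\eta_\gamma}$ maps $\omega$ onto $\eta_\gamma+1$, and $\eta_\gamma\ge\kappa_\gamma$. So $V_{\kappa_\gamma}^{\mathcal Q}$ is countable in $N$, and by $(*)$ the stem $t_\gamma$ is coded in $N$. This proves (a). By $(*)$ again, $z\in N$.

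For $\gamma\le\alpha<\beta$ consider the reals of
$$\mathcal Q[\vec w\restriction(\alpha+1)][H\restriction\kappa_{\alpha+1}].$$
They form an elementary set which contains $z$ and a code for $\bar s_\alpha$. By Lemma 5(b) its trace is $X(\mathcal Q,\kappa_{\alpha+1})=X_{\alpha+1}$. So $s_\beta$ is a $z$-extension of $s_\gamma$.

Next, the part of $h'$ above $\eta_\gamma$ is generic over $\mathcal Q[\vec w][H\restriction(\eta_\gamma+1)]$. By Lemma 5(c) it is therefore generic over $L\langle z,H\restriction(\eta_\gamma+1),\bar s_\beta\rangle$.

As $\beta$ was arbitrary, $(s_\gamma,z)$ is compatible with every member of $G$, and $(H\restriction(\eta_\gamma+1),z)$ is compatible with every member of $H$. By genericity they belong to these filters. $\dashv$

**Lemma 8.** *For $m\ge n$, every function from $\omega_1$ to $\boldsymbol\delta^1_m$ in $L(\mathbb R)[G][H]$ is bounded.*

*Proof.* Let $(t_0,y_0)$ force that $\dot f$ is such a function. For a stem $t$ and an ordinal $\xi$, at most one value of $\dot f(\xi)$ is forced by conditions with stem $t$. Let $\Phi(t)$ be the supremum of these values, as $\xi$ ranges below the length of the chain in $t$. Then $\Phi\in L(\mathbb R)$ and $\Phi(t)<\boldsymbol\delta^1_m$.

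By Facts 4 and 5 there is a universally Baire function $U$ taking each code for a stem $t$ to an index for a wellfounded $\Sigma^1_m$ relation of rank at least $\Phi(t)$. Strengthen $(t_0,y_0)$ to be seeded for the graph of $U$, with seed $\mathcal P$.

By Lemma 2(c), the range of $U^{\mathcal P}$ is a $\Sigma^1_n$ set of such indices. The disjoint sum of the corresponding relations is $\Sigma^1_m$ and wellfounded. So it has some rank $\zeta<\boldsymbol\delta^1_m$.

Let $G*H$ contain the strengthened condition. By Lemma 7(a) and $(*)$, each $t_\gamma$ past $t_0$ has a code in the domain of $U^{\mathcal P}$. Hence $\Phi(t_\gamma)\le\zeta$. By Lemma 6 each value of $\dot f$ is forced by conditions $(t_\gamma,z)$ with $\gamma$ arbitrarily large. So $\zeta$ bounds $\dot f$. $\dashv$

**Lemma 9.** *$L(\mathbb R)[G][H]$ satisfies $\mathrm{DC}_{\omega_1}$.*

*Proof.* Every set in this model is definable from $G$, $H$, an ordinal and a real. By always using the least possible ordinal, we reduce to the following statement. Suppose that a relation $R$ relates each countable sequence $\vec r$ of reals to at least one real. Then there is $\langle r_\xi\mid\xi<\omega_1\rangle$ such that $R(\langle r_{\xi'}\mid\xi'<\xi\rangle,r_\xi)$ for all $\xi$.

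Let a condition force that $\dot R$ is such a relation. Relate a real $d$ coding a pair $(t,\vec r)$ to those $(z,r)$ for which $(t,z)$ forces $\dot R(\vec r,r)$. This relation is in $L(\mathbb R)$. Let $U$ be a universally Baire uniformization of it. Strengthen the condition to be seeded for the graph of $U$, with seed $\mathcal P$. Let $G*H$ contain it, and say that its stem is $t_{\gamma_0}$.

For $\gamma>\gamma_0$ we define a sequence $\vec r_\gamma$ of length at most $\gamma$. We start with the empty sequence and take unions at limits. Since $H_{\eta_\gamma}$ maps $\omega$ onto $\eta_\gamma+1$ and $\eta_\gamma\ge\gamma$, it yields a canonical real $d_\gamma$ coding $(t_\gamma,\vec r_\gamma)$. If $U(d_\gamma)=(z,r)$ is defined, let $\vec r_{\gamma+1}$ be $\vec r_\gamma$ followed by $r$. Otherwise let $\vec r_{\gamma+1}=\vec r_\gamma$.

The recursion up to and including stage $\gamma$ is definable over $(HC,\in,U)$ from $t_\gamma$ and $\gamma_0$. So whenever $U(d_\gamma)=(z,r)$, Lemma 7(b) gives $(t_\gamma,z)\in G*H$, and therefore $R(\vec r_\gamma,r)$ holds.

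By Lemma 7(a) and $(*)$, the pair $(d_\gamma,U(d_\gamma))$ belongs to $U^{\mathcal P}$. This set is projective, and the domain of $U$ is in $L(\mathbb R)$. So although $U$ need not belong to $L(\mathbb R)$, the recursion can be carried out in $L(\mathbb R)[G][H]$.

Finally, suppose that $\vec r_\gamma$ were eventually constant, with value $\vec r$. Then $\vec r\in L(\mathbb R)$. By Lemma 6, for arbitrarily large $\gamma$ some $(t_\gamma,z)\in G*H$ forces $\dot R(\vec r,r)$ for some $r$. But then $U(d_\gamma)$ is defined, a contradiction. So the union of the $\vec r_\gamma$ has length $\omega_1$. $\dashv$

We can now finish the proof of the Theorem. The model $L(\mathbb R)[G][H]$ has no new reals, and in it $\lambda$ has cardinality $\omega_1$. Since $\delta\le(\lambda^+)^{L(\mathbb R)}$, every ordinal below $\delta$ has cardinality at most $\omega_1$ there. By Lemma 8, $\delta$ is $\omega_2$ and is regular.

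Now force with functions from ordinals below $\delta$ into $\mathbb R$, ordered by extension. Descending $\omega_1$-sequences in this forcing have lower bounds. So by Lemma 9 it adds no new $\omega_1$-sequences of ordinals or reals, and it preserves $\omega_1$ and $\delta$.

The generic maps $\delta$ onto $\mathbb R$. Hence the extension satisfies ZFC and $2^\omega\le\omega_2$. Its reals are those of $V$, so its $\boldsymbol\delta^1_n$ is $\delta=\omega_2$. It also has a prewellordering of the reals of length $\delta$, so $2^\omega=\omega_2$. $\dashv$

The model reached before the last forcing has a property worth recording separately.

**Theorem 2.** *Under the same assumptions, for each $n\ge3$ there is a generic extension of $L(\mathbb R)$, with the same reals, which satisfies $\mathrm{ZF}+\mathrm{DC}_{\omega_1}+\boldsymbol\delta^1_n=\omega_2$, and in which $\boldsymbol\delta^1_m$ has cofinality greater than $\omega_1$ for every $m\ge n$.*

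**Remark.** Our ZFC models satisfy $2^\omega=\omega_2$. So they do not settle the question of Woodin [99] whether $\mathrm{AD}^{L(\mathbb R)}$ implies $\Theta^{L(\mathbb R)}\le\omega_3$. We have not tried to minimize the large cardinal assumption.

The main theorem also determines where decompositions into $\aleph_1$ Borel sets can first fail.

**Theorem 3.** *Under the same assumptions, for each odd $n\ge3$ it is consistent with $\mathrm{ZFC}+\mathrm{AD}^{L(\mathbb R)}$ that every boldface $\Sigma^1_n$ set is a union of $\aleph_1$ Borel sets, while some $\Pi^1_n$ set is not.*

*Proof.* In the model of the Theorem, $\Sigma^1_n$ sets are $\lambda$-Suslin and $|\lambda|=\omega_1$. So they are unions of $\aleph_1$ analytic sets, and hence of $\aleph_1$ Borel sets. A complete $\Pi^1_n$ set carries a $\Pi^1_n$-norm of length $\boldsymbol\delta^1_n=\omega_2$, and this norm is bounded on each of its Borel subsets. $\dashv$

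## References

Claverie-Schindler [09] Increasing $u_2$ by a stationary set preserving forcing, Journal of Symbolic Logic 74.

Cummings-Džamonja-Magidor-Morgan-Shelah [17] A framework for forcing constructions at successors of singular cardinals, Transactions of the American Mathematical Society 369; arXiv:1403.6795.

Cummings-Friedman-Golshani [15] Collapsing the cardinals of HOD, Journal of Mathematical Logic 15.

De Bondt-Veličković [23] Increasing the second uniform indiscernible by strongly ssp forcing, arXiv:2212.13797.

Foreman-Magidor [95] Large cardinals and definable counterexamples to the continuum hypothesis, Annals of Pure and Applied Logic 76.

Friedman-Woodin [95] $\boldsymbol\delta^1_2$ without sharps, arXiv:math/9509209.

Hjorth [96] Two applications of inner model theory to the study of $\Sigma^1_2$ sets, Bulletin of Symbolic Logic 2.

Ketchersid-Larson-Zapletal [07] Increasing $\boldsymbol\delta^1_2$ and Namba-style forcing, Journal of Symbolic Logic 72.

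Larson [04] **The Stationary Tower**, University Lecture Series 32, American Mathematical Society.

Martin [83] The largest countable this, that, and the other, in **Cabal Seminar 79–81**, Lecture Notes in Mathematics 1019.

Martin-Steel [94] Iteration trees, Journal of the American Mathematical Society 7.

Mitchell [82] How weak is a closed unbounded ultrafilter?, in **Logic Colloquium '80**, North-Holland.

Moschovakis [09] **Descriptive Set Theory**, second edition, American Mathematical Society.

Neeman [95] Optimal proofs of determinacy, Bulletin of Symbolic Logic 1.

Neeman [02] Optimal proofs of determinacy II, Journal of Mathematical Logic 2.

Radin [82] Adding closed cofinal sequences to large cardinals, Annals of Mathematical Logic 22.

Sargsyan [21] Hjorth's reflection argument, arXiv:2105.06403.

Steel [83] Scales on $\Sigma^1_1$ sets, in **Cabal Seminar 79–81**, Lecture Notes in Mathematics 1019.

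Steel [95] Projectively well-ordered inner models, Annals of Pure and Applied Logic 74.

Steel [09] The derived model theorem, in **Logic Colloquium 2006**, Cambridge University Press.

Steel [10] An outline of inner model theory, in **Handbook of Set Theory**, Springer.

Steel-Van Wesep [82] Two consequences of determinacy consistent with choice, Transactions of the American Mathematical Society 272.

Woodin [99] **The Axiom of Determinacy, Forcing Axioms, and the Nonstationary Ideal**, de Gruyter.
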